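\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Tq}{T_{\mathrm{qf}}}
\newcommand{\Aq}{A_{\mathrm{qf}}}
\newcommand{\Lab}{L^{\mathrm{ab}}}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

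\title{The space of framed points in an affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The approximation theorem of Segal, May and Milgram identifies $\Omega^n\Sigma^nX$, for connected $X$, with a configuration space. We prove its counterpart in motivic homotopy theory over a field of characteristic zero. For every $n$ and every connected motivic space $X$, the $n$-fold $\PP^1$-loop space of the $n$-fold $\PP^1$-suspension of $X$ is equivalent to the space of framed finite subschemes of $\A^n$ with labels in $X$. The stable case $n=\infty$ is due to Garkusha and Panin. We also replace $\A^n$ by an arbitrary smooth quasi-projective variety, and we give a group-completion model for the sphere $S^1\wedge(\PP^1)^{\wedge n}$ which needs no hypothesis on $X$.
\end{abstract}

\maketitle

\section{Introduction}

For a connected based space $X$, finite subsets of $\RR^n$ labelled by $X$ form a model of $\Omega^n\Sigma^nX$ \cite{may,segal}. McDuff \cite{mcduff} extended this to manifolds, where the loop space becomes a space of sections. For disconnected $X$ one has to group complete. Caruso and Waner \cite{cw} did so with signed cubes. Okuyama \cite{okuyama} did so with intervals, comparing his space with the loop space of the configurations in $\RR^{n-1}$ labelled by $\Sigma X$. He intended this as a step towards approximation theorems for loops with respect to spheres other than $S^n$. The spheres in his case were representation spheres, for which see \cite{rs,juran}.

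In algebraic geometry the relevant spheres are
\[T^n=\A^n/(\A^n-0)\simeq(\PP^1)^{\wedge n},\]
taken in the homotopy theory of Morel and Voevodsky \cite{mv}. Voevodsky \cite{voevodsky} proposed \emph{framed correspondences} as the analogue of configurations. Garkusha and Panin \cite{gp} proved that they model $\Omega_T^\infty\Sigma_T^\infty X$, and this led to the recognition principle for infinite $\PP^1$-loop spaces \cite{ehksy}. These theorems are stable, and their proofs use transfers which are available only for $n=\infty$. For finite $n$, Cazanave \cite{cazanave} described $[\PP^1,\PP^1]$ by rational functions, Bachmann \cite{bachmann} identified the $\mathbb G_m$-loop space of a split reductive group with its affine Grassmannian, and Asok, Bachmann and Hopkins \cite{abh} proved a Freudenthal theorem, which compares $X$ with $\Omega_T\Sigma_TX$ in a range. As far as we know, no approximation theorem for $\Omega_T^n\Sigma_T^nX$ has been proved. The purpose of this paper is to prove one.

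Let $M$ be a smooth variety of dimension $n$. A \emph{framed point} of $M$ is a closed point $z$ together with a germ $\varphi\colon(M,z)\to(\A^n,0)$ having an isolated zero. We write $C(M,X)$ for the presheaf of finite sets of framed points with labels in $X$. In a family, framed points may collide and form a multiple zero, and a point disappears when its label becomes the base point. If $X=Y_+$ for a smooth scheme $Y$, then $C(\A^n,X)$ is exactly Voevodsky's presheaf $\mathrm{Fr}_n(-,Y)$. We write $L$ for motivic localization. Our main result is the following.

\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic zero, and let $X$ be a pointed simplicial presheaf on smooth $k$-schemes such that $LX$ is connected. For every $n\geq1$ the scanning map
\[\alpha\colon C(\A^n,X)\longrightarrow\Omega_T^n\Sigma_T^nX\]
is a motivic equivalence. More generally, let $\Mb$ be smooth and projective of pure dimension $n$, let $D\subset\Mb$ be a strict normal crossing divisor, possibly empty, and put $M=\Mb-D$. Then
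\[\alpha\colon C(M,X)\longrightarrow\underline{\Map}_*\bigl(\Mb_+/D_+,\,L(T^n\wedge X)\bigr)\]
is a motivic equivalence.
\end{thm}

For example, if $m>n$ then $\Omega_T^nT^m$ is the localization of the explicit presheaf of sets $C(\A^n,T^{m-n})$. Every smooth quasi-projective variety of dimension $n$ occurs as an $M$, so the second statement is a motivic form of McDuff's theorem, or of nonabelian Poincar\'e duality. For an $\ell$-adic statement of this kind on curves, see \cite{gl}.

As in topology, one additional real direction removes the hypothesis on $X$. Attach to each point of $\A^n$ a word in framed and labelled germs, to be read as a row of particles on a real line over that point. This gives a presheaf of monoids $C^+(\A^n,X)$. Allowing inverse letters gives a presheaf of groups $I(\A^n,X)$, which corresponds to Okuyama's space of intervals. By the group completion of a presheaf of monoids $N$ we mean $\Omega LBN$.

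\begin{thm}\label{thm:completion}
Let $k$ have characteristic zero and let $X$ be any pointed simplicial presheaf. The group completions of $C^+(\A^n,X)$ and $I(\A^n,X)$ are both equivalent to $\Omega\,\Omega_T^n\Sigma_T^n\Sigma X$.
\end{thm}

The classical proofs push particles towards a boundary in order to obtain a quasifibration. This cannot be done in $\A^n$, and we use two other features of framed points. First, over a henselian base a configuration is just a finite collection of independent germs. Passing to configurations is therefore an exact operation, and the lower central series reduces the theorem to the case of labels in abelian groups. Secondly, in the abelian case configurations are the global sections of a sheaf on $\Mb$, up to error terms which blow-ups annihilate. Derived global sections commute with $\A^1$-localization for formal reasons. Neither transfers nor a cancellation theorem are needed.

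Several ingredients are borrowed. Passing to quasi-finite supports goes back to Suslin \cite{suslin} and Friedlander and Voevodsky \cite{fv}, and was applied to framed correspondences in \cite{gnp}. Our treatment of the error terms adapts a blow-up argument for sheaves with transfers \cite{fv}, \cite[Lecture 13]{mvw}. Theorem \ref{thm:completion} is deduced from Theorem \ref{thm:main} by looping, as in \cite{segal,okuyama}.

We do not prove a group-completion theorem for $C(\A^n,X)$ itself, without the additional circle. We also leave positive characteristic open. The proof works over any infinite perfect field for which ideals on smooth varieties can be principalized by smooth blow-ups.

In \S2 we set up configuration spaces with labels in a quasi-finite presheaf. In \S3 we define $C(M,X)$ and construct two modifications of it. In \S4 we define $\alpha$, state the abelian case as Proposition \ref{prop:key}, and prove both theorems. Proposition \ref{prop:key} is proved in \S5. Throughout, $k$, $n$, $M$, $\Mb$ and $D=D_1\cup\dots\cup D_r$ are as in Theorem \ref{thm:main}.

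\section{Configuration spaces and quasi-finite presheaves}

Let $\Sm$ be the category of smooth separated $k$-schemes of finite type. Unless we say otherwise, presheaves take values in pointed simplicial sets. Connectivity, fibre sequences and local equivalences refer to the Nisnevich topology. A \emph{motivic space} is an $L$-local presheaf. We write $\Delta^j$ for the algebraic simplex and $\Sing Y$ for the diagonal of $Y(-\times\Delta^\bullet)$. We use the following theorems of Morel.
\begin{enumerate}
\item[(M1)] If $Y$ is $c$-connected, $c\geq0$, then so is $LY$ \cite[Theorem 6.38]{morel}.
\item[(M2)] $L$ preserves fibre sequences with simply connected base \cite[Theorem 6.53]{morel}, \cite[Theorem 2.3.3]{aww}.
\item[(M3)] The Postnikov sections of a connected motivic space are motivic spaces. A pointed motivic space is $c$-connected if its sections over all finitely generated extension fields of $k$ are $c$-connected \cite[\S6.1]{morel}, \cite[Lemma 6.1.3]{morel2}.
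\item[(M4)] The motivic localization $\Lab$ of complexes of abelian presheaves preserves connective complexes. On complexes whose homology lies in degrees $\geq2$, it agrees with $L$ under the Dold--Kan correspondence \cite[\S6.2]{morel}.
\end{enumerate}

For $\sigma\subset\{1,\dots,r\}$ put $D_\sigma=\bigcap_{i\in\sigma}D_i$, with $D_\emptyset=\Mb$. The sheaf $M^+=\Mb_+/D_+$ is the total cofibre of the cube of the $(D_\sigma)_+$. We put
\[\Omega^MY=\underline{\Map}_*(M^+,LY).\]
For $M=\A^n\subset\PP^n$ we have $M^+\simeq T^n$, so $\Omega^M=\Omega_T^n$. A scheme of dimension at most $n$ has Nisnevich homotopy dimension at most $n$. Hence (M1) and (M3) give
\begin{equation}\label{eq:conn}
Y\text{ is $c$-connected}\ \Longrightarrow\ \Omega^MY\text{ is $(c-n-r)$-connected}.
\end{equation}

\begin{defn}
Consider pairs $(U,V)$ of objects of $\Sm$ equipped with an \'etale map $V\to M\times U$. A morphism $(U',V')\to(U,V)$ consists of a map $U'\to U$ and a map $V'\to V$ covering $M\times U'\to M\times U$. A \emph{relative presheaf} is a presheaf $\cF$ on this category. It is \emph{quasi-finite} if for every simplex $s\in\cF(U,V)$ there is a closed subset $Z\subset V$, quasi-finite over $U$, such that $s|_{V-Z}=*$.
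\end{defn}

Any presheaf $Y$ on $\Sm$ is regarded as a relative presheaf by $Y(U,V)=Y(V)$. For $W\in\Sm$ put $\cF^W(U,V)=\cF(U\times W,V\times W)$. An \emph{$\A^1$-homotopy} is a map $\cF\to(\cF')^{\A^1}$, and $\Sing\cF$ is the diagonal of $\cF^{\Delta^\bullet}$. A map $f$ is a \emph{$\Sing$-equivalence} if $\Sing f$ is a weak equivalence on all $(U,V)$ with $U$ and $V$ affine. We use the same terms for presheaves on $\Sm$, where a $\Sing$-equivalence is a motivic equivalence.

For fixed $U$, let $\cF_U$ be the degreewise sheafification of $\cF(U,-)$ on the small Nisnevich site of $M\times U$. A map $f\colon U'\to U$ induces $f^*\cF_U\to\cF_{U'}$.

\begin{defn}
The \emph{configuration space} $C_M(\cF)$ is the following presheaf on $\Sm$. Its sections over $U$ are those $s\in\cF_U(M\times U)$ which equal $*$ outside some closed subset of $M\times U$ that is finite over $U$.
\end{defn}

The functor $C_M$ preserves finite products and commutes with diagonals. It also preserves $\A^1$-homotopies, because there is a natural map $C_M(\cF^{\A^1})\to C_M(\cF)^{\A^1}$ compatible with evaluation at $0$ and $1$.

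Let $S$ be the henselization of a smooth scheme at a point $u$, and let $z$ be a closed point of $M\times u$. The \emph{germ} $\cF_z$ is the filtered colimit of $\cF(U,V)$, where $U$ runs over the Nisnevich neighbourhoods of $u$ and $V$ over those of $z$ in $M\times U$. We write $\prod'$ for the set of tuples almost all of whose entries are $*$.

\begin{lem}\label{lem:stalk}
If $\cF$ is quasi-finite, then the stalk of $C_M(\cF)$ at $S$ is $\prod'_z\cF_z$, where $z$ runs over the closed points of $M\times u$.
\end{lem}

\begin{proof}
By finite presentation we may work over $S$ itself. A closed subscheme $Z\subset M\times S$ which is finite over $S$ is a disjoint union of henselian local schemes. So $M\times S$ is covered by the complement of $Z$ together with any Nisnevich neighbourhoods of the closed points of $Z$. It follows that a section supported on $Z$ is determined by its germs at these points. Its other germs are trivial.

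Conversely, let a nontrivial germ be represented by $s\in\cF(S,V)$, trivial outside a quasi-finite closed subset $Z\subset V$. Since $S$ is henselian, after shrinking $V$ we may assume that $Z$ is local and finite over $S$. The map $Z\to M\times S$ is then finite and unramified, with trivial residue extension at the closed point. Hence it is a closed immersion. Shrinking $V$ again, we may assume that $Z$ is the full preimage of its image. Now $s$ glues with $*$ along an elementary Nisnevich square. The sections obtained in this way at distinct points $z$ have disjoint supports, so finitely many of them can be combined.
\end{proof}

Thus, on quasi-finite presheaves, $C_M$ takes germwise weak equivalences to local equivalences. On stalks it preserves filtered colimits and exact sequences of groups.

We shall apply several functors on groups to relative presheaves. Let $B$ be the diagonal of the nerve, and let $F(P)$ be the free group on a pointed set $P$, with the base point as unit. For a group $g$, let $\Phi g=F^{\bullet+1}g$ be its standard free simplicial resolution. With $\Gamma_s$ the lower central series, put
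\[N_sg=\Phi g/\Gamma_s\Phi g,\qquad N_\infty g=\Phi g,\qquad A_sg=\Gamma_s\Phi g/\Gamma_{s+1}\Phi g.\]
We extend these functors to simplicial groups by taking diagonals.

In each degree they are functors of the underlying pointed set which preserve the point and filtered colimits. Any such functor, applied degreewise, preserves weak equivalences of simplicial sets \cite[\S4]{bf}. It also preserves quasi-finiteness, since each of its elements involves only finitely many sections. Therefore $B$, $N_s$ and $A_s$ preserve quasi-finiteness, $\A^1$-homotopies and $\Sing$-equivalences.

Call a simplicial group $g$ \emph{simple} if $\pi_0g$ acts trivially by conjugation on $\pi_jg$ for all $j\geq0$.

\begin{lem}\label{lem:lcs}
\begin{enumerate}
\item There are integers $c_s\to\infty$ such that $\Gamma_s\Phi g$ is $c_s$-connected for every connected simplicial group $g$.
\item For all $j$ and $s$ there is $s'\geq s$ such that $\pi_j\Gamma_{s'}\Phi g\to\pi_j\Gamma_s\Phi g$ is trivial for every simple $g$.
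\end{enumerate}
\end{lem}

\begin{proof}
A weak equivalence of degreewise free simplicial groups induces one on abelianizations. By \cite{dold} it then induces one on each $\Gamma_s/\Gamma_{s+1}$, and hence on each $\Gamma_s$. We may therefore replace $\Phi g$ by the Kan loop group of its classifying space. Now (1) is Curtis's connectivity theorem \cite{curtis}. For a single $g$, statement (2) is the convergence of the lower central series tower of a nilpotent space \cite[III.6 and IV.4]{bk}.

Suppose that no $s'$ works for all simple $g$, and choose a counterexample $g_{s'}$ for each $s'$. The restricted product of the $g_{s'}$ is simple and has each of them as a retract. This contradicts the statement for a single $g$.
\end{proof}

\section{The space of framed points in $M$}

\begin{defn}
Let $\Aq(U,V)$ be the set of maps $\varphi\colon V\to\A^n$ such that $\varphi^{-1}(0)$ is quasi-finite over $U$. Put
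\[\Tq=\Aq/(\A^n-0)\ \subset\ T^n,\]
the quotients being taken in presheaves. This relative presheaf is quasi-finite. For a presheaf $X$ on $\Sm$ define
\begin{gather*}
C(M,X)=C_M(\Tq\wedge X),\\
C^+(M,X)=C_M\bigl(J(\Tq\wedge X)\bigr),\qquad I(M,X)=C_M\bigl(F(\Tq\wedge X)\bigr),
\end{gather*}
where $J(P)$ is the free monoid on a pointed set $P$.
\end{defn}

\begin{example}
Let $Y\in\Sm$. A section of $C(M,Y_+)$ over $U$ consists of a closed subset $Z\subset M\times U$ finite over $U$, an \'etale neighbourhood $V$ of $Z$, a map $\varphi\colon V\to\A^n$ with $\varphi^{-1}(0)=Z$, and a map $V\to Y$. These data are taken up to shrinking $V$. For $M=\A^n$ this is a framed correspondence of level $n$ \cite{voevodsky,gp}.
\end{example}

\begin{lem}\label{lem:invariance}
The functor $C(M,-)$ preserves motivic equivalences.
\end{lem}

\begin{proof}
By Lemma \ref{lem:stalk} it preserves local equivalences and, on stalks, filtered colimits. It also preserves $\A^1$-homotopies and diagonals. Each map $X\to X^{\Delta^j}$ is an $\A^1$-homotopy equivalence, so $C(M,X)\to C(M,\Sing X)$ is a motivic equivalence. Now $LX$ is the colimit obtained by applying $\Sing$ and local fibrant replacement alternately \cite[\S2.3]{mv}. Hence $C(M,X)\to C(M,LX)$ is a motivic equivalence, and the lemma follows.
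\end{proof}

The next lemma is the local input to scanning.

\begin{lem}\label{lem:moving}
The inclusion $\Tq\to T^n$ is a $\Sing$-equivalence.
\end{lem}

\begin{proof}
Let $U$ and $V$ be affine. The simplicial sets $\Sing\Aq(U,V)$ and $\Sing\A^n(V)$ both contain $\Sing(\A^n-0)(V)$, and $\Sing\A^n(V)$ is a contractible Kan complex. It thus suffices to show that every map from the boundary of a $j$-simplex to $\Sing\Aq(U,V)$ extends over the simplex, for $j\geq0$.

Choose an extension $\psi\colon V\times\Delta^j\to\A^n$, ignoring quasi-finiteness. Let $\delta=t_0\cdots t_j$ be the product of the barycentric coordinates, and put $U_0=U\times\{\delta\neq0\}$. For $h\in\cO(V)^n$, the map $\psi+\delta h$ is another extension. We need an $h$ for which its zero set is finite over each point of $U_0$.

Fix $m>\dim U_0$. Choose a finite-dimensional subspace $\mathcal P\subset\cO(V)^n$ whose elements, over $\bar k$, take arbitrary values at any $m$ distinct points of $V$. Let $Z$ be the variety of tuples $(b,v_1,\dots,v_m,h)$, where $b\in U_0$, $h\in\mathcal P$, and the $v_i$ are distinct zeros of $\psi+\delta h$ lying over $b$. The $v_i$ have $mn$ parameters and impose $mn$ independent linear conditions on $h$. So
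\[\dim Z\leq\dim U_0+\dim\mathcal P.\]
If $\psi+\delta h$ has infinitely many zeros over some $b$, the fibre of $Z\to\mathcal P$ over $h$ has dimension at least $m$. Such $h$ lie in a constructible set of dimension at most $\dim U_0+\dim\mathcal P-m<\dim\mathcal P$. Since $k$ is infinite, some $h\in\mathcal P$ avoids this set.
\end{proof}

Our first modification of $C(M,X)$ replaces the labels by groups. For a pointed set $P$ and a group $g$, let $P\otimes g$ be the free product of copies of $g$ indexed by $P-*$. We write its generators as $p\otimes x$. The natural map $P\wedge Bg\to B(P\otimes g)$ is a weak equivalence. By taking diagonals, the same holds for simplicial $P$ and $g$.

For the rest of this section, fix a presheaf $K$ of simplicial groups on $\Sm$, and put
\[\cG=\Tq\otimes K,\qquad G=T^n\otimes K.\]
Then $\cG$ is quasi-finite, and there are sectionwise weak equivalences
\begin{equation}\label{eq:groups}
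\Tq\wedge BK\longrightarrow B\cG\longleftarrow B\Phi\cG,\qquad T^n\wedge BK\longrightarrow BG\longleftarrow B\Phi G.
\end{equation}

\begin{lem}\label{lem:groups}
The homomorphism $\cG\to G$ is a $\Sing$-equivalence. Moreover, $G$ is joined to a presheaf $G'$ of connected simplicial groups on $\Sm$ by homomorphisms which are $\Sing$-equivalences.
\end{lem}

\begin{proof}
For each group $g$ the functor $-\otimes g$ preserves weak equivalences. So $-\otimes K$ preserves $\Sing$-equivalences, and the first claim follows from Lemma \ref{lem:moving}. The mapping cone of $\A^n-0\to\A^n$ maps by $\Sing$-equivalences to both $T^n$ and $\Sigma(\A^n-0)$. The latter is sectionwise connected, so we may take $G'=\Sigma(\A^n-0)\otimes K$.
\end{proof}

The germs of $\cG$ are free products, so their lower central series need not converge. Our second modification is a thickening of $\cG$ which corrects this.

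Let $\cK$ be a quasi-finite relative presheaf of simplicial groups. Define $\cK^{[W]}(U,V)$ to be the subgroup of $\cK^W(U,V)$ consisting of the sections which are trivial outside $Z\times W$, for some closed $Z\subset V$ quasi-finite over $U$. Then $\cK^{[W]}$ is quasi-finite and $\cK^{[\Delta^0]}=\cK$. Let $\Sing'\cK$ be the diagonal of $\cK^{[\Delta^\bullet]}$, and put
\[\widetilde\cG=\colim\bigl(\cG\to\Sing'\cG\to\Sing'\Sing'\cG\to\cdots\bigr).\]

\begin{lem}\label{lem:thickening}
For $1\leq s\leq\infty$, the map $C_M(BN_s\cG)\to C_M(BN_s\widetilde\cG)$ is a motivic equivalence.
\end{lem}

\begin{proof}
A linear contraction of $\Delta^j$ shows that $\cK\to\cK^{[\Delta^j]}$ is an $\A^1$-homotopy equivalence through homomorphisms. So it remains an $\A^1$-homotopy equivalence after applying $C_MBN_s$. This functor commutes with diagonals and, on stalks, with filtered colimits of quasi-finite presheaves. Motivic equivalences are closed under both operations.
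\end{proof}

\begin{lem}\label{lem:simple}
Every germ $\widetilde\cG_z$ is a simple simplicial group.
\end{lem}

\begin{proof}
The operation $\Sing'$ does not change the group of vertices. So $\pi_0\widetilde\cG_z$ is generated by elements $a=\varphi\otimes x$, with $\varphi\in\Aq(U,V)$ and $x\in K_0(V)$. We may assume $\varphi(z)=0$, since otherwise the germ of $a$ is trivial. The map $V\to\A^n\times U$ defined by $\varphi$ is then quasi-finite at $z$. Shrink $V$ so that this map is quasi-finite everywhere and $\varphi+e_1$ has no zero, where $e_1=(1,0,\dots,0)$. Then
\[a_t=(\varphi+te_1)\otimes x\]
is a vertex of $\cG(U\times\A^1,V\times\A^1)$, with $a_0=a$ and $a_1=1$.

After further shrinking, an element of $\pi_j\widetilde\cG_z$ is represented by a $j$-simplex $b\in\cK(U,V)$ with trivial faces, where $\cK$ is some finite stage of the colimit. Suppose that $b$ is trivial outside the quasi-finite closed set $Z$. Regard $a_t$ as a degenerate $j$-simplex. Then $a_tba_t^{-1}$ has trivial faces and is trivial outside $Z\times\A^1$. It therefore represents an element of $\pi_j\cK^{[\Delta^1]}(U,V)$ whose two ends are $aba^{-1}$ and $b$. These two ends have the same class in $\pi_j\Sing'\cK(U,V)$.
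\end{proof}

\section{The map $\alpha$ and the proof of Theorem \ref{thm:main}}

Let $\cF$ be a relative presheaf, $Y$ a presheaf on $\Sm$, and $\cF\to Y$ a map. A section of $C_M(\cF)$ over $U$ gives a section of the sheafification of $Y$ over $M\times U$. Its support is finite over $U$, hence closed in $\Mb\times U$. So it extends to a section over $\Mb\times U$ which equals $*$ near $D\times U$. This defines the \emph{scanning map}
\[\alpha\colon C_M(\cF)\longrightarrow\Omega^MY,\]
which is natural in the map $\cF\to Y$. The map in Theorem \ref{thm:main} is the case $\Tq\wedge X\to T^n\wedge X$.

\begin{prop}\label{prop:key}
Let $\cA$ be a quasi-finite relative presheaf of simplicial abelian groups, and let $A$ be a presheaf of simplicial abelian groups on $\Sm$. If a homomorphism $\cA\to A$ is a $\Sing$-equivalence, then $\alpha\colon C_M(B^2\cA)\to\Omega^MB^2A$ is a motivic equivalence.
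\end{prop}

We prove this in \S5. To pass from it to the theorem we need a fact about towers. Here ``sheaf'' means a Nisnevich sheaf of homotopy types.

\begin{lem}\label{lem:tower}
Let $E\to\{E_s\}$ be a map from a pointed connected sheaf to a tower of such sheaves, with connected fibres $R_s$. Suppose that for all $j$ and $s$ there is $s'\geq s$ such that $\pi_jR_{s'}\to\pi_jR_s$ is trivial. Then
\[\colim_s\Map(E_s,W)\longrightarrow\Map(E,W)\]
is an equivalence for every truncated sheaf $W$.
\end{lem}

\begin{proof}
Let $W$ be $m$-truncated, and let $E_s^{[q]}$ be the $(q+1)$-fold fibre product of $E$ over $E_s$. By descent, $\Map(E_s,W)$ is the totalization of $[q]\mapsto\Map(E_s^{[q]},W)$. Totalizations of $m$-truncated spaces commute with filtered colimits. So it suffices to show that, for each $q$, restriction to the diagonal gives an equivalence
\[\colim_s\Map(E_s^{[q]},W)\simeq\Map(E,W).\]

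The first projection and the diagonal make $E_s^{[q]}$ a pointed object over $E$, with fibre $R_s^q$ over the base point. Since $E$ is connected, the maps in this tower are eventually trivial on each homotopy sheaf over $E$. A map of pointed $(j-1)$-connected objects which is trivial on $\pi_j$ lifts to the $j$-connected cover of its target. Applying this for $j=1,\dots,m$ in turn, we find for each $s$ an $s'$ such that $E_{s'}^{[q]}\to E_s^{[q]}$ factors through a pointed $m$-connected object $E'$ over $E$. For such an object $\Map(E',W)\simeq\Map(E,W)$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:invariance}, both sides of $\alpha$ are invariant under motivic equivalences of $X$. Since $LX$ is connected, it is locally equivalent to its subpresheaf of simplices with all vertices at the base point. Taking Kan loop groups, we may assume that $X=BK$. We use the notation of \S3, and consider the maps
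\[\alpha_s\colon C_M(BN_s\cG)\longrightarrow\Psi_s:=\Omega^MBN_sG\qquad(1\leq s\leq\infty).\]
By \eqref{eq:groups} it suffices to prove that $\alpha_\infty$ is a motivic equivalence.

We first show by induction that $\alpha_s$ is a motivic equivalence for finite $s$. The functor $N_1$ is trivial. For any simplicial group $g$, the subgroup $A_sg$ is central in $N_{s+1}g$. So $BA_sg$ acts freely on $BN_{s+1}g$ with quotient $BN_sg$. The Borel construction $Qg$ of this action gives a natural weak equivalence $Qg\to BN_sg$ and a natural fibre sequence
\[BN_{s+1}g\longrightarrow Qg\longrightarrow B^2A_sg.\]
The Borel construction is built degreewise from finite products. Hence $Q\cG$ is quasi-finite, and $C_M$ carries the sequence for $\cG$ to a fibre sequence. Its base $B^2C_M(A_s\cG)$ is simply connected, as is $B^2A_sG$. By (M2) we obtain a map of fibre sequences
\[
\begin{CD}
LC_M(BN_{s+1}\cG)@>>>LC_M(BN_s\cG)@>>>LC_M(B^2A_s\cG)\\
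@VVV @VVV @VVV\\
\Psi_{s+1}@>>>\Psi_s@>>>\Omega^MB^2A_sG.
\end{CD}
\]
The map $A_s\cG\to A_sG$ is a $\Sing$-equivalence by Lemma \ref{lem:groups}. So the right vertical map is an equivalence by Proposition \ref{prop:key}, and this completes the induction. In particular $\Psi_s$ is connected for finite $s$, by (M1).

Next we compare $\Psi_\infty$ with $\Psi_s$. By Lemma \ref{lem:groups} we may replace $G$ here by $G'$. The fibre sequence
\[B\Gamma_s\Phi G'\longrightarrow B\Phi G'\longrightarrow BN_sG'\]
has simply connected base, so $L$ preserves it. By Lemma \ref{lem:lcs}(1) and \eqref{eq:conn}, the connectivity of $\Psi_\infty\to\Psi_s$ tends to infinity with $s$. In particular $\Psi_\infty$ is connected.

Finally, consider the commutative diagram
\[
\begin{CD}
C_M(B\Phi\widetilde\cG)@<<<C_M(B\Phi\cG)@>{\alpha_\infty}>>\Psi_\infty\\
@VVV @VVV @VVV\\
C_M(BN_s\widetilde\cG)@<<<C_M(BN_s\cG)@>{\alpha_s}>>\Psi_s.
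\end{CD}
\]
The two left horizontal maps are motivic equivalences by Lemma \ref{lem:thickening}, and so is $\alpha_s$. By Lemma \ref{lem:stalk}, the fibre of the left vertical map is connected, and its $j$th homotopy sheaf has stalks
\[\textstyle\prod'_z\pi_{j-1}\Gamma_s\Phi\widetilde\cG_z.\]
By Lemmas \ref{lem:simple} and \ref{lem:lcs}(2), the left column satisfies the hypothesis of Lemma \ref{lem:tower}.

Let $W$ be a truncated motivic space. Apply $\Map(-,W)$ to the diagram and take the colimit over $s$. Both outer vertical maps become equivalences. Hence $\alpha_\infty$ induces an equivalence on $\Map(-,W)$. The spaces $LC_M(B\Phi\cG)$ and $\Psi_\infty$ are connected, so their Postnikov sections are motivic spaces by (M3). By the Yoneda lemma, $L\alpha_\infty$ is an equivalence on all Postnikov sections. It is therefore an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:completion}]
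For a pointed simplicial set $P$, the natural maps $\Sigma P\to BJ(P)\to BF(P)$ are weak equivalences. Take $P=\Tq\wedge X$ and apply $C_M$, which commutes with $B$. Lemma \ref{lem:stalk} gives local equivalences
\[C(\A^n,\Sigma X)\longrightarrow BC^+(\A^n,X)\longrightarrow BI(\A^n,X).\]
Since $\Sigma X$ is connected, Theorem \ref{thm:main} identifies the localization of the first term with $\Omega_T^n\Sigma_T^n\Sigma X$. Now take loop spaces.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}

We regard $\cA$ and $A$ as chain complexes and work in the derived $\infty$-category of abelian presheaves. An \emph{$\Lab$-equivalence} is a map inverted by $\Lab$. We write $R\Gamma$ for Nisnevich hypercohomology. On noetherian schemes of finite dimension it commutes with homotopy colimits, so
\[\Lab A=\Sing R\Gamma(-,A).\]
Let $\Omega^M_{\mathrm{ab}}A$ be the total fibre of the cube $\sigma\mapsto(\Lab A)(D_\sigma\times-)$. It is $\Lab$-local.

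Let $j\colon M\times U\to\Mb\times U$ be the inclusion. For any complex $\cA$ of relative presheaves put
\[\Pi(\cA)(U)=R\Gamma(\Mb\times U,\,j_!\cA_U).\]
Extension by zero commutes with pullback, so this is a presheaf in $U$. The linear version of the scanning map factors as
\begin{equation}\label{eq:chain}
C_M(\cA)\longrightarrow\Pi(\cA)\longrightarrow\Pi(A)\longrightarrow\Omega^M_{\mathrm{ab}}A.
\end{equation}
We shall show that all three maps are $\Lab$-equivalences.

A \emph{smooth pair} $(W,Y)$ is a smooth scheme with a smooth closed subscheme. We use twice the following fact \cite[\S3.2]{mv}. Every smooth pair has a finite Zariski cover such that each finite intersection $(W_1,Y_1)$ of its members shares an \'etale neighbourhood of $Y_1$ with $(\A^c\times Y_1,\,0\times Y_1)$, for some $c$.

\begin{lem}\label{lem:formal}
The second and third maps in \eqref{eq:chain} are $\Lab$-equivalences.
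\end{lem}

\begin{proof}
The functor $\Pi$ commutes with homotopy colimits. It preserves $\A^1$-homotopies, because there is a natural map $\Pi(\cA^{\A^1})\to\Pi(\cA)^{\A^1}$. Hence $\Pi(\cA)\to\Pi(\Sing\cA)$ is an $\Lab$-equivalence, and the same holds for $A$. For affine $U$, the map $(\Sing\cA)_U\to(\Sing A)_U$ is a quasi-isomorphism of complexes of sheaves. This proves the assertion for the second map.

For a smooth pair $i\colon Y\to W$ put $A^h(W,Y)=R\Gamma(Y,i^*A_W)$, where $A_W$ is the sheafification of $A$ on the small site of $W$. This is contravariant in the pair, and $A^h(Y,Y)=R\Gamma(Y,A)$. We claim that
\begin{equation}\label{eq:hensel}
A^h(W\times-,Y\times-)\longrightarrow R\Gamma(Y\times-,A)
\end{equation}
is an $\Lab$-equivalence. Both sides satisfy Mayer--Vietoris for open covers of $W$. Both are unchanged when $W$ is replaced by an \'etale neighbourhood of $Y$. So we may assume $W=\A^c\times Y$. Scalar multiplication then deforms the pair $(W,Y)$ onto $(Y,Y)$, and \eqref{eq:hensel} is an $\A^1$-homotopy equivalence.

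Let $i_\sigma$ be the inclusion of $D_\sigma\times U$ in $\Mb\times U$. One checks on stalks that $j_!j^*$ is the total fibre of the cube of functors $i_{\sigma*}i_\sigma^*$. Hence $\Pi(A)(U)$ is the total fibre of the cube $A^h(\Mb\times U,D_\sigma\times U)$. By \eqref{eq:hensel}, the localization of the $\sigma$th vertex is
\[\Sing R\Gamma(D_\sigma\times-,A)=(\Lab A)(D_\sigma\times-).\]
This proves the assertion for the third map.
\end{proof}

The first map in \eqref{eq:chain} need not be a local equivalence, because the closure of a quasi-finite subset need not be quasi-finite. We control the difference as follows.

For $U\in\Sm$ and a finite set $\cI$ of coherent ideals on $U$, let $U_\cI\subset U$ be the subsheaf of those maps $U'\to U$ under which each member of $\cI$ generates a locally principal ideal. The zero ideal is allowed.

\begin{defn}
An abelian Nisnevich sheaf on $\Sm$ is \emph{negligible} if each of its sections is locally a section, over some $U$, whose restriction to some $U_\cI$ vanishes.
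\end{defn}

Subsheaves, quotients and direct sums of negligible sheaves are negligible. The sheaves $Q_\cI=\ZZ(U)/\ZZ(U_\cI)$ are negligible. Every negligible sheaf is a quotient of a direct sum of sheaves $Q_\cI$ with $U$ connected.

\begin{lem}\label{lem:negligible}
If $\mathcal N$ is negligible, then $\Lab\mathcal N=0$.
\end{lem}

\begin{proof}
Let $b\colon U'\to U$ be the blow-up of a smooth, nowhere dense centre $Y$ with ideal $\mathfrak a$. Put $Q_b=\ZZ(U)/\ZZ(\im b)$, where $\im b$ is the image sheaf. Suppose that a map from a connected smooth scheme to $U$ makes $\mathfrak a$ locally principal. Either $\mathfrak a$ becomes invertible, and the map lifts to $U'$. Or $\mathfrak a$ becomes zero, and the map lands in $Y$ and lifts locally to the exceptional projective bundle. Thus $U_{\{\mathfrak a\}}\subset\im b$, and $Q_b$ is negligible.

We claim that $\Lab Q_b=0$. The construction of $Q_b$ satisfies Mayer--Vietoris for open covers of $U$. Since $\im b$ contains $U-Y$, it is also unchanged when $U$ is replaced by an \'etale neighbourhood of $Y$. So we may assume $U=\A^c\times Y$. Multiplication by $t\in\A^1$ preserves $\im b$, and at $t=0$ it maps $U$ into $\im b$. Hence the identity of $Q_b$ is $\A^1$-homotopic to zero.

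Now let $U$ be connected and let $\cI$ be given. By Hironaka \cite{hironaka}, there are blow-ups $b_l\colon U_l\to U_{l-1}$ with smooth centres, for $1\leq l\leq m$ and with $U_0=U$, which make the product of the nonzero members of $\cI$ invertible. Then $U_m\to U$ factors through $U_\cI$. Filter $\ZZ(U)$ by the images of the $\ZZ(U_l)$. This shows that $Q_\cI$ is an iterated extension of quotients of the $Q_{b_l}$.

We prove by induction on $c$ that $\Lab\mathcal N$ is $c$-connective for all negligible $\mathcal N$. The case $c=0$ is (M4). Assume it for $c$. If $\mathcal N'$ is negligible and $\Lab\mathcal N'$ is $(c+1)$-connective, then every quotient of $\mathcal N'$ has $(c+1)$-connective localization, because the kernel is negligible. This applies first to the quotients of the $Q_b$. So every $\Lab Q_\cI$ is $(c+1)$-connective. It then applies to the quotients of direct sums of the $Q_\cI$, that is, to all negligible sheaves.
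\end{proof}

\begin{lem}\label{lem:closure}
Let $U\in\Sm$ be affine, and let $\Lambda\subset\Mb\times U$ be a constructible set with finite fibres over $U$. There is a finite set $\cI$ of ideals on $U$ with the following property. For every $f\colon U'\to U$ in $U_\cI$ with $U'$ connected, the preimage of $\Lambda$ lies in a closed subscheme of $\Mb\times U'$ which is finite over $U'$.
\end{lem}

\begin{proof}
By noetherian induction, $U$ is a finite union of locally closed subschemes $Y_l$ such that the part of $\Lambda$ over $Y_l$ lies in a closed subscheme of $\Mb\times Y_l$ finite and flat over $Y_l$. This subscheme is classified by a map from $Y_l$ to a Hilbert scheme of points $H_l$ of $\Mb$. Embed $H_l$ as a closed subscheme of a projective space $\PP^{e_l}$. After refining the stratification, we may assume that $Y_l\to\PP^{e_l}$ is given by functions $a_{l0},\dots,a_{le_l}\in\cO(U)$ with no common zero on $Y_l$. Let $\mathfrak a_l$ be the ideal they generate, and put $\cI=\{\mathfrak a_l\}$.

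If $\mathfrak a_l\cO_{U'}=0$, then $f^{-1}(Y_l)$ is empty. Otherwise $\mathfrak a_l\cO_{U'}$ is invertible, and the functions $a_{li}$ define a map $g_l\colon U'\to\PP^{e_l}$. Pull back the universal family to the closed subscheme $g_l^{-1}(H_l)$ of $U'$. The result is closed in $\Mb\times U'$ and finite over $U'$. It contains the part of the preimage of $\Lambda$ lying over $f^{-1}(Y_l)$. Take the union over $l$.
\end{proof}

\begin{lem}\label{lem:support}
If $\cA$ is quasi-finite, then $C_M(\cA)\to\Pi(\cA)$ is an $\Lab$-equivalence.
\end{lem}

\begin{proof}
Filtering the complex by its terms, we may assume that $\cA$ is a single presheaf of abelian groups. The map $C_M(\cA)(U)\to H^0(\Mb\times U,j_!\cA_U)$ is injective. So the cohomology sheaves of the cone are associated with its cokernel and with the presheaves $H^i(\Mb\times U,j_!\cA_U)$, $i>0$. The cone is the colimit of its truncations. By Lemma \ref{lem:negligible} it therefore suffices to show that these sheaves are negligible.

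Let $U$ be affine and let $c\in H^i(\Mb\times U,j_!\cA_U)$, $i\geq0$. Cohomology commutes with filtered colimits. So $c$ comes from $H^i(\Mb\times U,j_!\cB)$, where $\cB\subset\cA_U$ is generated by finitely many presheaf sections $s_l\in\cA(U,V_l)$. Each $s_l$ vanishes outside a quasi-finite closed set $Z_l\subset V_l$. Let $\Lambda$ be the union of the images of the $Z_l$. It is constructible and has finite fibres over $U$. The stalks of $j_!\cB$ vanish at all Nisnevich points lying over the complement of $\Lambda$.

Take $\cI$ as in Lemma \ref{lem:closure}, and let $f\colon U'\to U$ be in $U_\cI$ with $U'$ connected. The class $f^*c$ comes from the cohomology of $f^*j_!\cB$. This sheaf is the direct image of a sheaf on a closed subscheme $Z\subset\Mb\times U'$ finite over $U'$. Over a henselization $S$ of $U'$, the scheme $Z$ becomes a finite disjoint union of henselian local schemes. If $i>0$, it follows that $f^*c$ vanishes over $S$.

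If $i=0$, then $f^*c$ vanishes on each component whose closed point lies over $D$, since the stalk of $f^*j_!\cB$ at that point is zero. The other components lie in $M\times S$. So over $S$ the section $f^*c$ belongs to $C_M(\cA)$.

In both cases the image of $c$ in the cohomology sheaf of the cone vanishes on $U_\cI$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Lemmas \ref{lem:formal} and \ref{lem:support}, the composite \eqref{eq:chain} induces an equivalence $\Lab C_M(\cA)\simeq\Omega^M_{\mathrm{ab}}A$. Shift both complexes up by two and pass to their underlying spaces. By (M4), the left side becomes $LC_M(B^2\cA)$ and the right side becomes $\Omega^MB^2A$. The map between them is $L\alpha$.
\end{proof}

\end{document}
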